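\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Spin}{\mathrm{Spin}}

\begin{document}
\title{Topological Monodromy of Spectral Curves in the Hitchin System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{introduction}

This paper determines the monodromy of the smooth spectral curves of the rank $n$ Hitchin system as a subgroup of the mapping class group. We convert the problem into one about maps between surfaces, and solve that problem combinatorially.

Let $M$ be a compact Riemann surface of genus $g>1$, with canonical bundle $K$ and tangent bundle $T$. A point of the Hitchin base $A=\bigoplus_{j=2}^nH^0(M,K^j)$ defines a spectral curve
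\[
\lambda^n+a_2\lambda^{n-2}+\cdots+a_n=0
\]
in the total space of $K$ \cite{Hitchin}. Let $A^s\subset A$ be the locus where this curve is smooth. Fix such a curve $S$, with projection $p:S\to M$. Its genus is $h=n^2(g-1)+1$. We study the image $\Gamma$ of
\[
\pi_1(A^s)\to\Mod(S).
\]
The monodromy of the Hitchin fibration is the action of $\Gamma$ on the Prym part of $H_1(S)$.

For $n=2$ the curve is determined by its branch points. Copeland \cite{Copeland} showed, for hyperelliptic $M$ of genus greater than 2, that the braids they trace form the kernel of the map from the surface braid group to $H_1(M)$. See \cite{Walker,BaragliaSchaposnik} for general $M$. Baraglia \cite{Baraglia} computed the action of $\Gamma$ on $H_1(S)$ for every $n$. To our knowledge, $\Gamma$ itself has not been determined for any $n\geq3$.

Donaldson \cite{Donaldson} asked which simple closed curves on a member of a linear system are vanishing cycles. On toric surfaces, and for sufficiently ample systems on simply connected surfaces, the monodromy is governed by a higher spin structure, and outside exceptional cases it has finite index in the mapping class group \cite{Salter,BanerjeeSalter}. Our ambient surface has the fundamental group of $M$, and $\Gamma$ has infinite index.

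Adjunction gives $K_S\cong p^*K^n$, and hence a bundle map
\[
\Phi:TS\to T^n
\]
covering $p$, which is an isomorphism on each fiber. Let $G\subset\Mod(S)$ be the stabilizer of the homotopy class of $\Phi$. Since $\Phi$ varies continuously over $A^s$, we have $\Gamma\subset G$. The mapping torus of an element of $G$ is a spin 3-manifold with a map to $M$. Its bordism class gives a homomorphism
\[
\theta:G\to Q=\Omega_3^{\Spin}(M)/\langle\eta[S]\rangle,
\]
where $\eta$ is the nonbounding spin circle. Our main result says that there are no further constraints.

\begin{theorem}\label{thm.main}
Let $g\geq3$ and $n\geq3$, with $(n,g)\neq(3,3)$. Then
\[
1\to\Gamma\to G\xrightarrow{\ \theta\ }Q\to1
\]
is exact. The index of $\Gamma$ in $G$ is $2^{2g}$ for $n$ odd and $2^{2g+1}$ for $n$ even.
\end{theorem}

A null-homotopy of a loop in $M$ trivializes $T^n$ along it. So $\Phi$ assigns a winding number to each curve in $S$ whose image is null-homotopic.

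\begin{theorem}\label{thm.vanishing}
Under the same hypotheses, a simple closed curve $c\subset S$ is a vanishing cycle if and only if
\begin{itemize}
\item $p(c)$ is null-homotopic and $c$ has winding number zero, and
\item $S\setminus c$ is connected and $\pi_1(S\setminus c)\to\pi_1(M)$ is onto.
\end{itemize}
\end{theorem}

The same statements hold for $GL(n)$, as the coefficient $a_1$ can be removed by a translation. We keep the hypotheses of Theorem \ref{thm.main} throughout. They imply $(n-1)(g-1)\geq6$.

Proposition \ref{prop.theta} shows that $\theta$ is onto and trivial on $\Gamma$. The main work is the opposite bound. Edmonds \cite{Edmonds} and Gabai--Kazez \cite{GabaiKazez} put a single map between surfaces into normal form. Theorems \ref{thm.marking} and \ref{thm.models} do this for a one-parameter family of maps homotopic to $p$. Section \ref{sec.cyclic} shows that $\Gamma$ contains the symmetries of every normal form. It uses Copeland's braid group picture, Baraglia's cyclic spectral curves, and the framed mapping class groups of \cite{CS,PCS}. Section \ref{sec.monodromy} counts the $\Gamma$-orbits of normal forms with a central extension of the kind used for Hurwitz spaces in \cite{FV}. Bordism invariants of mapping tori go back to Kreck \cite{Kreck}, and occur in the monodromy of hypersurfaces in \cite{RW2}.

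\section{The bordism invariant}\label{sec.bordism}

We take $S$ to be a cyclic curve $\lambda^n=a$, where $a\in H^0(M,K^n)$ has $d=n(2g-2)$ simple zeroes. As $p$ has points of total ramification, it is onto on $\pi_1$. Since $\pi_1(M)$ has trivial center, the space of maps homotopic to $p$ is contractible. Hence for $\psi\in G$ a homotopy from $\Phi$ to $\Phi\circ d\psi$ is unique up to full rotations of the fibers of $T^n$.

Such a homotopy maps the mapping torus of $\psi$ to $M$, and identifies its vertical tangent bundle with the pullback of $T^n$. Fix a square root of $T^n$, and give the base circle its bounding spin structure. We obtain a class in $\Omega_3^{\Spin}(M)$. A full rotation changes this class by $\eta[S]$, so its image $\theta(\psi)\in Q$ is well defined. Bundles over a pair of pants show that $\theta$ is a homomorphism.

We write $T_c$ for the Dehn twist about $c$. On a framed surface, $T_c$ changes the winding number of a transverse path by that of $c$ for each signed crossing.

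\begin{proposition}\label{prop.theta}
The homomorphism $\theta$ is onto and vanishes on $\Gamma$. The order of $Q$ is $2^{2g}$ for $n$ odd and $2^{2g+1}$ for $n$ even.
\end{proposition}

\begin{proof}
A loop in $A^s$ bounds a disc in $A$. For a generic disc, the spectral curves over it form a smooth 4-manifold which maps to $M$. By adjunction the determinant of its stable tangent bundle is the pullback of $T^n$. It is therefore a spin null-bordism of the mapping torus, and $\theta(\Gamma)=0$.

The spin bordism groups of a point in degrees $1,2,3$ are $\Z/2,\Z/2,0$, and $M$ is stably a wedge of spheres. Thus
\[
\Omega_3^{\Spin}(M)\cong H_1(M;\Z/2)\oplus\Z/2.
\]
The first component records the Arf invariants of the preimages of curves. The second records the class of the preimage of a point. For $\eta[S]$ the second component is $n$ mod 2. A curve in $M$ can be moved across zeroes of $a$ until the cover is trivial over it. Its preimage is then $n$ isomorphic spin circles, so the first component vanishes for $n$ even. This gives the order of $Q$. For $n$ odd it also shows that $H_1(M;\Z/2)$ maps onto $Q$.

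Choose a disc in $M$ containing the zeroes of $a$, outside of which the cover is trivial \cite[\S3]{Baraglia}. Its preimage contains disjoint one-holed tori $H_0,H_1$ with Arf invariants $0,1$. Let $\ell$ be a nonseparating curve in one of the $n$ outer sheets. Join $H_0,H_1$ to $\ell$ by arcs. This gives curves $\ell_0,\ell_1,\ell_2$ which are parallel except that $H_i$ lies between $\ell_i$ and $\ell_{i+1}$. Put
\[
\psi=T_{\ell_0}T_{\ell_1}^{-2}T_{\ell_2}.
\]
This pushes the two tori around $\ell$ in opposite directions, so it preserves the homotopy class of $p$. On the support of $\psi$ we may assume that $p$ factors through a circle, and trivialize $T^n$. The winding numbers of the $\ell_i$ form an arithmetic progression, so $\psi\in G$.

The mapping torus differs from $S\times S^1$ by a spin 3-manifold mapping to that circle. There the preimage of a point is the connected sum of a torus with $H_0$ and $H_1$. The torus contains a bounding circle parallel to the base, so the total Arf invariant is 1. Thus $\theta(\psi)=[p(\ell)]$, and we obtain all of $H_1(M;\Z/2)$.

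Finally let $n$ be even, and let $c$ bound one outer sheet. It is separating and null-homotopic in $M$, so $T_c\in G$ and the winding number of $c$ is odd. The homotopy back to $\Phi$ makes an odd number of rotations on that sheet and none on the others. Hence the second component of $\theta(T_c)$ is nonzero.
\end{proof}

\section{Pictures}\label{sec.pictures}

Choose loops $\alpha_1,\ldots,\alpha_{2g}$ at a point $m\in M$ which cut $M$ into a polygon. Let $B$ be a small disc about $m$, let $M^\circ$ be the complement of its interior, and put $F=\pi_1(M^\circ)$. Cutting $M^\circ$ along the $\alpha_i$ gives a disc $D$. Its boundary has $4g$ \textbf{sides}, alternating with $4g$ arcs of $\partial B$, the \textbf{corners}.

Let $\Sigma$ be a closed connected oriented surface. A \textbf{marking} is a map $f:\Sigma\to M$ for which $f^{-1}(B)$ is a union of discs, each mapped diffeomorphically. These discs are the \textbf{vertices}. Each has a sign, its local degree. Markings which are homotopic through markings are regarded as the same.

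While working with one marking we hold its vertices fixed, and deform $f$ on their complement $\Sigma^\circ$ as a map to $M^\circ$. A loop is \textbf{null} if it is trivial in $F$. We use the same word for a path whose ends map to $D$, closing up its image in $D$.

\begin{lemma}\label{lem.cover}
Suppose $f$ has degree $k>0$. The image of $\pi_1(\Sigma^\circ)$ in $F$ has index dividing $k$. It is all of $F$ if $f$ is onto on $\pi_1$. Every point of $\Sigma^\circ$ lying over $\partial B$ is joined by a null path to a point of a positive vertex with the same image.
\end{lemma}

\begin{proof}
Lift $f$ to the cover of $M^\circ$ corresponding to the image. As $k\neq0$, the cover is finite, its degree divides $k$, and each of its boundary circles is the image of the boundary of a positive vertex. In particular it extends to an unbranched cover of $M$, through which $f$ factors. The lift is onto on $\pi_1$, and the three assertions follow.
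\end{proof}

If $f$ is transverse to the $\alpha_i$, their preimage in $\Sigma^\circ$ is its \textbf{picture}. It consists of labelled, co-oriented arcs and closed curves, called \textbf{edges} and \textbf{circles}, and it determines the marking. The complementary \textbf{regions} map to $D$. Each corner of a vertex, and each side of an edge or circle, has a \textbf{type}, namely its image in $\partial D$.

A boundary component of a region is either one side of a circle, or a \textbf{face} made of edges and corners. An edge is \textbf{folded} if it joins vertices of opposite signs. A face without folded edges covers $\partial D$. It therefore contains sides and corners of every type, and it passes corners of every type between any two sides of the same type.

By transversality, two pictures of one marking are related by isotopy and the following moves:
\begin{itemize}
\item the birth or death of a circle bounding an empty disc;
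\item a \textbf{band}, which is surgery along an arc $\beta$ in a region, with both ends on sides of the same type.
\end{itemize}
A band cuts its region along $\beta$. It also attaches a 1-handle with core $\beta$ to the regions on the far sides of the two ends.

A band from an edge or circle to itself creates a circle. A band between distinct edges is \textbf{neutral}. Deaths, and bands from a circle to another component, remove a circle, and we call them \textbf{descents}. A descent from a circle to an edge is \textbf{principal}. When a suitable edge is available, a death has the same result as a principal descent. We will often use the following observation.

\medskip
\noindent$(*)$ Take two disjoint bands, one a descent and the other neutral or a descent. If they do not join the same pair of components, they can be performed in either order without creating a circle.
\medskip

There is a relative version of the moves. Let $Y\subset\Sigma^\circ$ be a graph, each component of which meets a corner, such that all paths in $Y$ between corners are null. Since $M^\circ$ is aspherical, there are pictures disjoint from $Y$, and any two are related by moves disjoint from $Y$.

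Finally, cutting along a null curve and filling in the two boundary circles produces two \textbf{caps}. If an arc ends on a cap, any crossing with that arc can be pushed along it and around the cap. This removes the crossing and changes no class in $F$. We call this \textbf{pushing off}. It also removes self-crossings.

\section{Cancelling vertices}\label{sec.cancel}

The aim of this section is the following.

\begin{theorem}\label{thm.marking}
Any two markings of $S$ which are homotopic to $p$ and have $n$ vertices are the same.
\end{theorem}

A \textbf{cancelling arc} is an embedded null arc between vertices of opposite signs, whose ends have the same image in $\partial B$. We allow the two ends to slide simultaneously. A neighborhood of the arc and its two vertices is a disc with null boundary. Refilling it by a map to $M^\circ$ cancels the vertices. In a generic homotopy, preimages of $m$ are born and die in pairs, so any two markings homotopic to $p$ are connected by cancellations and their inverses.

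Call a picture \textbf{mixed} if some region has corners of both signs. A mixed picture has a \textbf{visible} cancelling arc, that is, one contained in a region. Indeed, we can run alongside a folded edge if there is one, and otherwise all faces have corners of all types.

\begin{lemma}\label{lem.exist}
A marking with vertices of both signs has a cancelling arc. A marking whose vertices all have one sign, and which has at least one vertex, has a picture without circles.
\end{lemma}

\begin{proof}
If a picture is not mixed and has a circle, then by connectedness some circle borders a region with a face. That face supplies a principal descent. Continue until the picture is mixed or has no circles. In the second case connectedness shows that it is mixed or has only one sign.
\end{proof}

Fix a marking of $S$ homotopic to $p$, with a negative vertex. For cancelling arcs $b,b'$, write $b\sim b'$ if the two cancelled markings are connected through markings with fewer vertices than the fixed one. We will show that this always holds.

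\begin{lemma}\label{lem.disjoint}
Disjoint cancelling arcs are equivalent.
\end{lemma}

\begin{proof}
If they have no vertex in common, cancel both.

If they share one vertex, the two results agree outside a disc, and each has one vertex in that disc. The two maps of the resulting annulus to $M^\circ$ differ by an element of the centralizer of $[\partial B]$ in $F$. This centralizer is generated by $[\partial B]$, so the difference is removed by rotating the vertex. The two markings are the same.

Suppose they share both vertices. A neighborhood of the arcs and vertices is an annulus. Each of its boundary curves runs along an arc of $\partial B$ at one vertex and retraces it at the other, so is null. Remove the annulus and cap off. Some component has positive degree. Its cap runs along part of the negative vertex. Lemma \ref{lem.cover} and pushing off give a cancelling arc from there to a third vertex. It is disjoint from both given arcs, and the previous case applies.
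\end{proof}

\begin{lemma}\label{lem.twist}
If a null simple closed curve $c$ crosses a cancelling arc $b$ once, then $T_cb\sim b$.
\end{lemma}

\begin{proof}
Twists about null curves preserve the marking, so they act on the equivalence classes. Cut along $c$ and cap off. The arc $b$ becomes two arcs from vertices to caps. If some component has vertices of both signs, it has a cancelling arc. After pushing off, that arc is disjoint from $b$ and from $T_cb$, and we are done. This covers every nonseparating $c$.

Otherwise we have components $S_+,S_-$, with $d_+$ positive and $d_-$ negative vertices respectively. Choose pictures on them without circles, isotoped off $b$, and let $R_\pm$ be the regions containing the caps. We may replace $b$ by any equivalent arc crossing $c$ once. Any corner of $R_+$ can be joined to a corner of $R_-$ of the same type by such an arc, disjoint from $b$. Sliding its ends past the next edge, and isotoping the pictures off it again, moves both caps to adjacent regions. By repeating this, we can make $R_+$ any prescribed region of $S_+$. The same holds for $R_-$.

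Suppose some region has two corners of the same type. By symmetry we may take it to be $R_+$, with $b$ ending at one of these corners. Run an arc from the other corner to $c$, and continue it parallel to $b$, either on the left or on the right. These two cancelling arcs are disjoint from $b$ and differ by $T_c$. Hence $T_c$ fixes the class of $b$.

In the remaining case $S_\pm$ are unbranched covers of $M$, with a total of $k$ handles attached inside regions. Since $d_+=n+d_-$, Euler characteristics give
\[
2k+2=(2g-2)(n^2-n-2d_-).
\]
The right side is a multiple of $4g-4\geq8$, so $k\geq3$. One of $S_\pm$ therefore has two handles. Drag them into one region, and bring the cap there. In this region of genus at least 2, a lantern relation expresses $T_c$ in terms of twists about six nonseparating curves. We can place the lantern so that $b$ enters through $c$, leaves through another boundary curve, and meets each of the six at most once. Each of these twists fixes the class of $b$, by the first paragraph.
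\end{proof}

\begin{lemma}\label{lem.visible}
The visible cancelling arcs of a mixed picture are all equivalent. A neutral band, a descent or a birth leaves at least one of them visible.
\end{lemma}

\begin{proof}
Consider two visible arcs with the same ends and disjoint interiors. If one leaves and returns on the same side of the other, they can be slid apart. If not, they differ by the twist about their union, a null curve which can be made to cross them once. They are equivalent by Lemmas \ref{lem.disjoint} and \ref{lem.twist}. Any tw arcs in a region with the same ends are joined by a chain of such pairs, namely the unicorn path of \cite{HPW}.

If there is a folded edge, the arcs along its two sides differ by a slide of the ends, and every visible arc can be made disjoint from one of them. If there is none, a visible arc joins different faces, so it does not separate its region. Any other visible arc can then be replaced by one with the same ends and disjo from the first. This proves the first assertion.

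For the second, only a band $\beta$ joining distinct components needs discussion. If there is a folded edge, $\beta$ touches at most one of its sides, and we use the other. If not, consider a region with both signs. The claim is clear unless $\beta$ separates this region. In that case $\beta$ joins two edges of one face, so both parts contain corners of every type of that face's sign. One of the parts also contains a face of the opposite sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.marking}]
Take two cancelling arcs of the fixed marking, pictures in which they are visible, and a sequence of moves between these pictures. We alter the sequence so that all its pictures are mixed.

Let $k$ be the largest number of circles in a non-mixed picture of the sequence. Then $k\geq1$. Consider a maximal run of non-mixed pictures with $k$ circles. The moves within it are neutral. By Lemma \ref{lem.visible}, a move from a non-mixed picture to a mixed one is a descent. So the moves leading out of the run at both ends are descents.

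By connectedness, each picture in the run has a principal descent onto a positive edge and one onto a negative edge. Any positive one and any negative one lie in different regions, and so commute by $(*)$. Every other descent or neutral band lies in a region which misses one of the two signs. It commutes with the principal descents of that sign. We can thus replace the run by pictures with fewer than $k$ circles.

By induction all pictures become mixed. Lemma \ref{lem.visible} then shows that the two arcs are equivalent. It follows that in a chain of cancellations and their inverses, any local maximum of the number of vertices can be lowered. A chain between markings with $n$ vertices therefore reduces to one with no cancellations.
\end{proof}

\section{Models}\label{sec.models}

We now fix the marking of Theorem \ref{thm.marking}. All its vertices are positive. A \textbf{model} is a picture of it with no circles and a single region $W$. The cyclic cover $p$ gives a model. As $W$ has at most $n$ faces, its genus is at least
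\[
\nu=h-gn=n(n-1)(g-1)-n+1\geq5n+1.
\]
A \textbf{slide} is a neutral band along a nonseparating arc of $W$. It produces another model.

\begin{theorem}\label{thm.models}
Any two models are connected by slides.
\end{theorem}

We first allow circles. A picture is \textbf{anchored} if one region $R$ contains all the faces, and
\[
2\operatorname{genus}(R)+\#\{\text{faces}\}\geq n+2.
\]
In particular $R$ has positive genus. Models are anchored. Descents do not decrease the left side, and neutral bands which do not separate $R$ preserve it. We call these moves, and their inverses between anchored pictures, \textbf{anchored moves}.

\begin{lemma}\label{lem.anchored}
Two models connected by anchored moves are connected by slides.
\end{lemma}

\begin{proof}
As in the last proof, we lower the maximal number of circles. Call two moves compatible if they satisfy $(*)$ and do not jointly separate $R$. They can then be performed in either order as anchored moves.

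In a picture with circles, a nonseparating neutral band is compatible with some principal descent. The same is true of a descent which is not principal. Principal descents from different boundary circles of $R$ can be chosen to be compatible. So it suffices to connect any two principal descents $\beta,\beta'$ from one boundary circle $c$ by a chain of compatible ones.

Using unicorn arcs, we may assume that $\beta$ and $\beta'$ are disjoint. If they end on the same edge, we insert a third arc, disjoint from both, from $c$ to another edge. This is possible since $R$ has $n$ sides of each type, and each component of $R\setminus(\beta\cup\beta')$ touches $c$.

So assume that they end on distinct edges $e,e'$. They are compatible unless they jointly separate $R$. In that case one of the two parts has positive genus. It contains disjoint, jointly nonseparating arcs $\beta_1$ from $c$ to $e'$ and $\beta_2$ from $c$ to $e$. The required chain is $\beta,\beta_1,\beta_2,\beta'$.
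\end{proof}

Fix a type of corner, and let $x_1,\ldots,x_n$ be the corners of that type. Put $q=2n-2$. An \textbf{anchor} $Y$ consists of $q$ disjoint null curves and $q$ disjoint null arcs. There are two arcs from $x_1$ to each $x_i$ with $i>1$. The $j$th arc crosses the $j$th curve once and misses the other curves.

A picture disjoint from $Y$ has a region containing all the $x_i$, and hence all the faces. This region has genus at least $n-1$, so the picture is anchored. A neutral band disjoint from $Y$ does not separate the region, because each part would contain some $x_i$. Thus all pictures disjoint from $Y$ lie in one class $\kappa(Y)$ under anchored moves. If $Y\cup Y'$ is a graph in which all paths between corners are null, some picture misses both anchors, and $\kappa(Y)=\kappa(Y')$.

A \textbf{neck system} is a family $C$ of disjoint null curves such that $S^\circ\setminus C$ is connected and its fundamental group maps onto $F$. Any subfamily is again a neck system. Any $q$ curves of $C$ are the curves of an anchor whose arcs miss the rest of $C$. To see this, cut along $C$, choose null paths from the corners to the caps, and push off.

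\begin{lemma}\label{lem.neck}
If $|C|\geq2q+1$, all such anchors have the same class $\kappa(C)$.
\end{lemma}

\begin{proof}
Let $Y,Y'$ be such anchors, with disjoint sets of curves. Push the arcs of $Y'$ off those of $Y$, one crossing at a time, over the caps of the curves of $Y$. The union of two successive anchors has only null paths, since the new loop goes around a null curve. The last anchor is disjoint from $Y$. Hence $\kappa(Y)=\kappa(Y')$. As $|C|\geq2q+1$, any two $q$-element subsets of $C$ are joined by a chain of successively disjoint ones.
\end{proof}

In particular, neck systems with $2q+1=4n-3$ curves in common have the same class.

\begin{proof}[Proof of Theorem \ref{thm.models}]
Let $P$ be any picture. In each region choose a maximal jointly nonseparating family of curves. Choose also a spanning tree of the graph dual to the circles of $P$ in $S$, and add a parallel copy of each circle outside the tree. Call the result a \textbf{cut system} of $P$. Any two cut systems of $P$ are joined by exchanges of one curve at a time, by \cite{HT} in the regions and by exchange of spanning trees.

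A cut system $C$ has at least $\nu$ curves. Indeed, cut along $C$ and all circles, and cap off. All regions become planar, so a component with $n_i$ vertices has genus at most $gn_i$. The circles in the tree separate $S\setminus C$, so $h-|C|\leq gn$.

By Lemma \ref{lem.cover}, the image of $\pi_1(S^\circ\setminus C)$ has index at most $n$ in $F$, and that of $\pi_1(S^\circ)$ is $F$. Reglue curves one at a time, choosing only those which enlarge the image. We find that $C$ becomes a neck system after deleting at most $\log_2n$ curves. The deleted curves can be chosen outside any given neck system in $C$.

Since $\nu-1-2\log_2n\geq4n-3$, all neck systems obtained in this way from cut systems of $P$ have the same class. Denote it by $\kappa(P)$.

Let $P'$ be obtained from $P$ by a band $\beta$. Choose $C$ so that its curves in the regions, with at most one exception, are disjoint from $\beta$ and jointly nonseparating after cutting along $\beta$. Delete the exception and the copies of circles touched by $\beta$. Delete at most $\log_2n$ more curves to get a neck system. It has at least $\nu-3-\log_2n\geq4n-3$ curves, and it extends to a cut system of $P'$. Hence $\kappa(P)=\kappa(P')$. Births and deaths plainly preserve $\kappa$, so $\kappa(P)$ is independent of $P$.

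If $P$ is a model, a cut system of $W$ is a neck system and carries an anchor inside $W$. So $P$ itself belongs to $\kappa(P)$. Now apply Lemma \ref{lem.anchored}.
\end{proof}

\section{Framings and holonomy}\label{sec.framing}

The region $W$ of a model maps to $D$, so $\Phi$ frames it. These framings all come from one framing of $S^\circ$, given by a trivialization of $T$ over $M^\circ$.

For a compact connected framed surface $U$ with boundary, let $\FF(U)$ be the group of mapping classes which preserve the framing relative to the boundary. A nonseparating curve of winding number zero is \textbf{admissible}. We use the following known results, for $U$ of genus at least 5.
\begin{itemize}
\item[(F1)] Framings with given boundary values are classified up to diffeomorphism by their Arf invariant \cite{RW1}, \cite[\S2]{CS}. Consequently $\FF(U)$ is transitive on admissible curves, and on nonseparating arcs with given ends and winding number. Every winding number occurs.
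\item[(F2)] The group $\FF(U)$ is generated by twists about admissible curves. If $U^+$ is $U$ with a 1-handle attached, and $c\subset U^+$ is admissible and crosses the handle once, then $\FF(U)$ and $T_c$ generate $\FF(U^+)$ \cite[\S5]{CS}.
\item[(F3)] For an isolated plane curve singularity of large genus (at least 7 suffices), not of type $A$ or $D$, the geometric monodromy group is $\FF(U)$. Here $U$ is the Milnor fiber with its Hamiltonian framing \cite{PCS}.
\end{itemize}

Fix an isomorphism $u:T\to T^n$ over a neighborhood of $B\cup\bigcup\alpha_i$. For a model we may take $f$ to be a covering over this neighborhood, and deform $\Phi$ to a bundle map covering $f$. A \textbf{labelled model} is a model together with a numbering of its vertices and a choice of this bundle map which equals $u\circ df$ on the vertices. We consider labelled models up to homotopy through such data.

The group $G$ acts on labelled models. The stabilizer of one is $\FF(W)$. Indeed, a stabilizing class can be made the identity outside $W$, and it preserves $\Phi$ relative to the vertices if and only if it does so relative to the edges as well.

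The wreath product $\Z\wr S_n$ acts transitively on the labellings of a given model, by renumbering vertices and by rotating $\Phi$ at each vertex. The diagonal element $(1,\ldots,1)$ acts trivially.

Along each edge, $\Phi$ has an integer winding number relative to $u\circ df$. The $n$ edges over $\alpha_i$ thus define an element of $\Z\wr S_n$, the \textbf{holonomy} along $\alpha_i$. We compose in the order of travel. Let $\RR\subset\Z\wr S_n$ consist of the elements which exchange two indices $j,k$, with shifts $t$ and $1-t$ for some $t\in\Z$, and which do nothing at the other indices.

A slide across $\alpha_i$ is the passage of a simple branch point of $f$ across $\alpha_i$. At a ramification point the ratio of $\Phi$ to $df$ has a simple pole. So the slide multiplies the holonomy along $\alpha_i$ on the left by an element $s$. This element lies in $\RR$ or in $\RR^{-1}$, according to the side of $\alpha_i$. We call $(i,s)$ the \textbf{type} of the slide. The reverse slide has type $(i,s^{-1})$.

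The shift $t$ is, up to sign and a constant, the winding number of the arc $\beta$. By (F1) all types occur, and two slides of the same type differ by an element of $\FF(W)$.

Any two types are realized by disjoint, jointly nonseparating arcs $\beta_1,\beta_2$, and then the slides commute. If they cross different $\alpha_i$, neither affects the type of the other. If they cross the same $\alpha_i$, we can put their ends in either order along the edges. Let their types be $s_1,s_2$, with $\beta_1$ nearer to the start of $\alpha_i$. Then
\begin{equation}\label{eq.types}
\begin{split}
&\text{after sliding along $\beta_2$, the type of $\beta_1$ is $s_1$;}\\
&\text{after sliding along $\beta_1$, the type of $\beta_2$ is $s_1s_2s_1^{-1}$.}
\end{split}
\end{equation}

Let $E$ be the group generated by $\RR$, and let $e_j$ be the standard basis of $\Z^n$. The square of an element of $\RR$ is $e_j+e_k$. As $n\geq3$, these squares generate the lattice $L$ of vectors with even sum. So $E$ is an extension of $S_n$ by $L$, and has index 2 in $\Z\wr S_n$. Any elements of $\RR^{\pm1}$ whose transpositions generate $S_n$ will generate $E$. The set $\RR$ is a single conjugacy class in $E$.

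\section{Cyclic spectral curves}\label{sec.cyclic}

This section contains the algebro-geometric input. An arc in $M$ between two zeroes of $a$, avoiding the other zeroes, has $n$ lifts to $S$. These are cyclically ordered. Two consecutive lifts form a simple closed curve, which we call a \textbf{cycle over the arc}. The following is essentially due to Baraglia \cite{Baraglia}. We include the argument because we need it at the level of curves.

\begin{lemma}\label{lem.arcs}
Every cycle over an arc is a vanishing cycle.
\end{lemma}

\begin{proof}
Let $M^{[d]}$ be the configuration space of $d$ unordered points. Loops of sections of $K^n$ with simple zeroes realize the whole kernel of $\pi_1(M^{[d]})\to H_1(M)$ \cite{DL}. For a general bundle of degree $d$, this is \cite[Lemma 1.5]{Nori} applied to the Abel map. It passes to $K^n$ because a general pencil in $|K^n|$ is transverse to the discriminant, and so deforms to a transverse pencil in every nearby linear system.

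The kernel acts transitively on arcs. Indeed, the full braid group does, and we can correct the class in $H_1(M)$ by moving a third point. So it suffices to treat one arc.

Let two zeroes of $a$ collide. The spectral curve acquires the singularity $\lambda^n=x^2$. The bundles $K^2,\ldots,K^n$ have no base points, so $A$ induces a versal deformation of this singularity. Its vanishing cycles include the cycles over the short arc between the two zeroes.
\end{proof}

Call a framed subsurface $U\subset S^\circ$ with null-homotopic image \textbf{good} if $\FF(U)\subset\Gamma$. A model is good if its region is. By (F2), subsurfaces of genus at least 5 in a good subsurface are good.

\begin{proposition}\label{prop.good}
Every model is good.
\end{proposition}

\begin{proof}
Let $\mu_0$ be the model given by $p$. Its region is the Milnor fiber of $\lambda^n=x^d$, and $\Phi$ gives the Hamiltonian framing. Join the zeroes of $a$ by a chain of arcs in $D$. The cycles over these arcs include the standard distinguished basis of this singularity \cite{Gabrielov}. By Lemma \ref{lem.arcs} and (F3), $\mu_0$ is good.

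At a good labelled model, whether a slide leads to a good model depends only on its type. If it does, we call the type good.

Let $\mu$ be good, and let $\beta_1,\beta_2$ be disjoint and jointly nonseparating. Write $\mu_1,\mu_2,\mu_{12}$ for the results of the slides, and suppose that $\mu_1$ is good. We claim that $\mu_2$ is good if and only if $\mu_{12}$ is.

Let $W_0$ be $W$ cut along both arcs, and let $h_1,h_2$ be the two new handles. The region of $\mu_2$ is obtained by attaching $h_2$ to the good surface $W\setminus\beta_2$. The region of $\mu_{12}$ is obtained by attaching $h_2$ to the good surface $W_0\cup h_1$. Choose an admissible curve $c\subset W_0\cup h_2$ crossing $h_2$ once. By (F2), each of the two models is good exactly when $T_c\in\Gamma$. This proves the claim.

By \eqref{eq.types}, we can realize any type at $\mu_1$ by an arc $\beta_2$ which has the same type at $\mu$. So $\mu$ and $\mu_1$ have the same good types. Placing $\beta_2$ in the other order shows more. For each $i$, the set of $s$ for which $(i,s)$ is good is invariant under conjugation by its own elements.

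Now take an arc between zeroes of $a$ which crosses $\alpha_i$ once and otherwise lies in $D$. A cycle $c$ over it meets the region of $\mu_0$ in two nonseparating arcs, one for each side of $\alpha_i$. After a slide along either arc, $c$ lies in the new region and crosses the new handle once. By Lemma \ref{lem.arcs} and (F2), that slide is good.

Thus for each $i$ we have good elements of both $\RR$ and $\RR^{-1}$ lying over all transpositions of consecutive sheets. They generate $E$, so by conjugation invariance all types are good at $\mu_0$. This property passes to adjacent models, and by Theorem \ref{thm.models} to all models.
\end{proof}

\section{monodromy}\label{sec.monodromy}

Let $X$ be the set of $\Gamma$-orbits of labelled models. By Proposition \ref{prop.good}, the effect of a slide on $X$ depends only on its type. Define
\[
\hat E=\big\langle\,[s],\ s\in\RR\ \big|\ [s][s'][s]^{-1}=[ss's^{-1}]\,\big\rangle.
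\]
By \eqref{eq.types}, slides give an action of $\hat E^{2g}$ on $X$, with one factor for each $\alpha_i$. The holonomy map $X\to(\Z\wr S_n)^{2g}$ is equivariant for left multiplication.

\begin{lemma}\label{lem.kernel}
The kernel of $\hat E\to E$ has order at most 2.
\end{lemma}

\begin{proof}
An element of $\hat E$ conjugates $[s]$ as its image conjugates $s$. So the kernel is central, and $[s]$ commutes with every lift of an element commuting with $s$.

The elements of $\RR$ with indices $j,j+1$ and $t=0$ satisfy the braid relations. Their lifts therefore do as well, and they generate $\hat E$. It follows that the preimage $\hat L$ of $L$ is generated by the squares $[s]^2$.

Commutators in $\hat L$ define an $S_n$-invariant pairing $\omega$ on $L$, with values in the kernel. If $v_j=v_k$, then $v$ commutes with each $s$ over $(jk)$, so $\omega(e_j+e_k,v)=1$. Hence
\[
\omega(e_j+e_k,v)=\varepsilon^{\,v_j-v_k}
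\]
for a single element $\varepsilon$. Exchanging $j$ and $k$ gives $\varepsilon^2=1$.

Work modulo $\varepsilon$, where $\hat L$ is abelian. All $s$ over $(jk)$ are conjugate under $L$, so they have a common square $[s]^2=A_{jk}$. For distinct $j,k,l,m$, the element $A_{jl}A_{jm}^{-1}$ lifts $e_l-e_m$. It therefore commutes with $[s]$, which gives
\[
A_{jl}A_{jm}^{-1}=A_{kl}A_{km}^{-1}.
\]
So $\hat L/\langle\varepsilon\rangle$ is generated by the $n$ elements $A_{12},\ldots,A_{1n},A_{23}$. It maps onto $L\cong\Z^n$, and hence isomorphically.
\end{proof}

\begin{lemma}\label{lem.orbits}
The group $\hat E^{2g}$ has at most two orbits on $X$, and only one if $n$ is odd.
\end{lemma}

\begin{proof}
By Theorem \ref{thm.models}, any two labelled models are related by slides and a relabelling. Relabelling commutes with slides, so the relabellings which can be achieved by slides form a subgroup of $\Z\wr S_n$. We show that it contains $E$.

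Join corners of the same type at vertices $j$ and $k$ by a nonseparating arc in $W$. On a neighborhood of the arc and the two vertices, deform $f$ to a double cover $z\mapsto z^2+b$ of a disc about $m=0$. Move the branch value $b$ once around $m$, keeping the map fixed near the boundary of this neighborhood. This performs $4g$ slides and returns to the same model with the two vertices exchanged. At the two vertices $z=\pm\sqrt{-b}$, the product of the values of $df$ winds once. So the resulting relabelling is an element of $\RR^{\pm1}$ over $(jk)$. Such elements generate $E$.

For $n$ odd, the trivial relabelling $(1,\ldots,1)$ lies outside $E$, so the subgroup is everything.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Fix a labelled model $\mu$. The stabilizer in $G$ of every labelled model lies in $\Gamma$, by Proposition \ref{prop.good}. So $\Gamma\psi\mapsto\Gamma\psi\mu$ is an injection of $\Gamma\backslash G$ into $X$. Its image consists of points with the same holonomy as $\mu$.

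By Lemma \ref{lem.kernel}, each $\hat E^{2g}$-orbit contains at most $2^{2g}$ such points. By Lemma \ref{lem.orbits}, the index $[G:\Gamma]$ is at most $2^{2g}$ for $n$ odd, and at most $2^{2g+1}$ for $n$ even. Proposition \ref{prop.theta} shows that $\Gamma\subset\ker\theta$, and that $\ker\theta$ has exactly this index.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.vanishing}]
Having a singularity at a given point of the total space of $K$ imposes three independent affine conditions on $A$. So the discriminant is irreducible, and the vanishing cycles form one $\Gamma$-orbit. The stated conditions are $G$-invariant. They hold for a cycle over an arc in $D$, which is admissible in the region of $\mu_0$. So they are necessary.

Two models related by a slide share an admissible curve. By (F1), Theorem \ref{thm.models} and Proposition \ref{prop.good}, the admissible curves in the regions of all models lie in one $\Gamma$-orbit. They are therefore vanishing cycles. It remains to show that a curve $c$ satisfying the conditions is nonseparating in the region of some model.

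Make $p$ constant on $c$, cut along $c$, and cap off. On the capped surface, cancel all negative vertices by Lemma \ref{lem.exist}, working away from the caps. Restore the neck, mapping it to a path in $M^\circ$. This gives a marking of $S$ with $n$ vertices in which $c$ is null. By Lemma \ref{lem.cover} and the second condition, $\{c\}$ is a neck system.

Choose a picture disjoint from $c$, and add two oppositely co-oriented circles parallel to $c$. Then $c$ belongs to a cut system, and hence to a neck system with at least $q$ curves. Take an anchor with $c$ among its curves, and a picture disjoint from that anchor. The curve $c$ does not separate the region $R$ of this picture. We can therefore remove all circles by principal descents disjoint from $c$. The result is the required model.
\end{proof}

\section{A note regarding the remaining cases}

The hypothesis $g\geq3$ is essential to our proof of Lemma \ref{lem.twist}. For $g=2$ the count there allows $k=1$, and the lantern relation is unavailable. The case $(n,g)=(3,3)$ is excluded only because there are too few curves in the cut systems of Section \ref{sec.models}. We do not know whether Theorem \ref{thm.main} holds in these cases. Our methods give no information on the kernel of $\pi_1(A^s)\to\Mod(S)$.

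\end{document}
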